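\documentclass[11pt]{article}
\usepackage[margin=2.0cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Lattices in a nilpotent Lie group \\ need not be bi-Lipschitz equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}
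\maketitle

\begin{abstract}
We show that two uniform lattices in the same connected Lie group need not be bi-Lipschitz equivalent, answering a question of Burago and Kleiner. More precisely, we exhibit simply connected nilpotent Lie groups in which two lattices are bi-Lipschitz equivalent exactly when their covolumes agree. There is such a group of dimension seven, and one of every step $s\geq 3$. Neither bound can be lowered. In the examples of prescribed step, a lattice does not even admit an injective Lipschitz map into a proper subgroup of finite index. The proofs compare the uniform tilings attached to two lattices at large scales, where a change of density would force one quantity to scale with two different exponents.
\end{abstract}

\section{Introduction}

A finitely generated group with a word metric can be studied up to quasi-isometry or up to bi-Lipschitz equivalence. The second relation requires a bijective quasi-isometry, and the problem of comparing the two goes back to Gromov \cite{Gromov}. They agree for non-amenable groups \cite{Whyte}. They differ for separated nets in the plane \cite{BK1,McMullen}, and Dymarz \cite{Dymarz} found the first groups for which they differ. Finitely presented examples followed in \cite{DPT}, and further ones in \cite{GT}. These groups are of lamplighter type, so they have torsion and exponential growth.

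The most basic source of quasi-isometric groups is a pair of uniform lattices in one connected Lie group $G$. Burago and Kleiner \cite{BK2} asked whether such lattices are always bi-Lipschitz equivalent. The answer is affirmative when $G$ is non-amenable \cite{Whyte}, and when $G$ is a stratified group or $\mathrm{SOL}$, see \cite{GT}. In a nilpotent Lie group it is affirmative for lattices of equal covolume \cite{DKLL}. To our knowledge, the general question has remained open, even for nilpotent groups.

A related setting appears in Berge's work \cite{Berge} on $\alpha$-modulation spaces. There a lattice in a stratified group is encoded by a covering with balls centered at its points, and function spaces are told apart through the large scale geometry of such coverings. In the decisive step, sizes that ought to be comparable are shown to grow with two different exponents, namely the homogeneous and the topological dimension. The choice of lattice is invisible in \cite{Berge}, because equivalent coverings need not be matched set by set. We will see that a conflict of exponents can also prevent such a matching, once the dilations are no longer automorphisms. For a simply connected nilpotent Lie group $G$ we consider four questions:

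\begin{enumerate}[label=\arabic*)]
\item Are all lattices in $G$ bi-Lipschitz equivalent? If not, which invariant separates them?
\item Is a lattice bi-Lipschitz equivalent to its subgroups of finite index, and to its products with finite groups?
\item Does each lattice at least admit an injective Lipschitz map into each other lattice?
\item What are the smallest step and the smallest dimension of a counterexample to 1)?
\end{enumerate}

\begin{theorem*}[Main Theorem]
There are simply connected nilpotent Lie groups $G$ admitting lattices such that two lattices $\Gamma,\Gamma'\subset G$ are bi-Lipschitz equivalent if and only if
\[\covol(\Gamma)=\covol(\Gamma').\]
The group $G$ can be chosen of dimension seven, or of any prescribed step $s\geq3$. In dimension at most six, and in step at most two, all lattices in a given group are bi-Lipschitz equivalent.
\end{theorem*}

The existence of equivalences in this statement is known, and is included to show sharpness. The new part is the obstruction. For the groups of prescribed step it takes a stronger form.

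\begin{theorem*}
For every $s\geq3$ there is a simply connected nilpotent Lie group of step $s$ admitting lattices such that, for any two of its lattices, an injective Lipschitz map $\Gamma\to\Gamma'$ exists if and only if $\covol(\Gamma)\geq\covol(\Gamma')$.
\end{theorem*}

The asymptotic cone alone cannot give these results, since its dilations multiply volume by any factor. We have to retain the lower order terms of the Lie bracket, which disappear in the cone. Several of our tools are borrowed. The rescaling is Pansu's \cite{Pansu1,Pansu2}, and was applied to Lipschitz injections in \cite{CP}. Extracting cohomological information from a quasi-isometry by averaging is due to Shalom \cite{Shalom} and Sauer \cite{Sauer}; see \cite{MST} for recent work in this direction. The derivative at infinity in Proposition \ref{prop:chain} is a version of the one found by Austin \cite{Austin} and Cantrell \cite{Cantrell}. Smoothing by a center of mass comes from \cite{BuK}, and was used to pull back forms on stratified groups in \cite{KMX}. Our contribution is to combine these into exact identities at each finite scale, from which the lower order terms can be read off.

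Section \ref{sec:prelim} fixes notation and recalls the positive results. In Section \ref{sec:blow} we rescale, smooth, and average a Lipschitz injection. Section \ref{sec:inj} treats the groups of prescribed step, and already settles the question of Burago and Kleiner. Section \ref{sec:seven} gives a second argument, which reaches dimension seven. We return to the four questions in Section \ref{sec:end}.

\section{Preliminaries}
\label{sec:prelim}

We write $|\cdot|$ for Euclidean and operator norms, and $\vol$ for Lebesgue measure. A linear map $A$ of a vector space induces a map $\Lambda A$ of its exterior algebra, and we abbreviate $(\Lambda A)z$ to $Az$.

\subsection{Nilpotent Lie Groups and Dilations}

Let $G$ be a non-trivial, connected and simply connected nilpotent Lie group whose Lie algebra $\g$ has step $s$. We identify $G$ with $\g$ by the exponential map. The group has a lattice precisely when $\g$ has a basis with rational structure constants, and every lattice is uniform, finitely generated and torsion-free \cite[Chapter 2]{Raghunathan}.

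Let $\g=\g^1\supset\g^2\supset\cdots$ be the lower central series. Choose subspaces with $\g^i=V_i\oplus\g^{i+1}$, and an inner product making them orthogonal. The \emph{dilation} $D_r$ acts on $V_i$ by $r^i$, so that $\det D_r=r^Q$ with $Q=\sum_i i\dim V_i$. For $x=\sum x_i$ with $x_i\in V_i$ we put $\|x\|=\max_i|x_i|^{1/i}$. For $\eps>0$ define
\begin{equation}\label{eq:bracket}
[X,Y]_\eps:=D_\eps[D_\eps^{-1}X,D_\eps^{-1}Y]=[X,Y]_0+\eps\mu_1(X,Y)+\eps^2\mu_2(X,Y)+\cdots,
\end{equation}
where $\mu_k(V_i,V_j)\subset V_{i+j+k}$. For $\eps\geq0$ we obtain a Lie algebra $\g_\eps$ and a group $G_\eps=(\g,*_\eps)$, with $G_1=G$. The product $x*_\eps y$ is a polynomial in $(\eps,x,y)$. In each of these groups $x^{-1}=-x$, lines through the origin are subgroups, and $\vol$ is a Haar measure. Moreover, $D_r:G_\eps\to G_{r\eps}$ is an isomorphism, and the projection $\pi:G_\eps\to V_1$ is a homomorphism.

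The group $G_0$ is stratified. An endomorphism or derivation of $\g_0$ is called \emph{graded} if it preserves every $V_i$. We use the following facts.

\begin{enumerate}[label=(F\arabic*)]
\item If $d_G$ is a left-invariant Riemannian distance on $G$, then $1+d_G(x,y)\asymp1+\|x^{-1}y\|$ \cite{Guivarch}.
\item An inner product on $V_1$ defines a Carnot--Carath\'eodory distance on $G_0$, comparable to $\|x^{-1}*_0y\|$. Lipschitz curves for this distance are horizontal, and hence determined by one point and their projection to $V_1$.
\item A bi-Lipschitz homeomorphism $h$ of $G_0$ has a Pansu differential $Dh$ almost everywhere, which is a graded automorphism. One has $\vol h(Z)=\int_Z|\det Dh|$, and the Lipschitz constant of $h$ is the essential supremum of the norm of $Dh|_{V_1}$ \cite{Pansu2,Magnani}.
\item An isometry of $G_0$ fixing the origin is a graded automorphism \cite{LO}.
\end{enumerate}

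The boundary operator of $\g_\eps$ acts on $\Lambda\g$ by
\[\partial_\eps(X_0\wedge\dots\wedge X_k)=\sum_{i<j}(-1)^{i+j}[X_i,X_j]_\eps\wedge X_0\wedge\cdots\widehat{X_i}\cdots\widehat{X_j}\cdots\wedge X_k.\]
It is a polynomial in $\eps$, and $\partial_{r\eps}=D_r\partial_\eps D_r^{-1}$. A tensor has \emph{weight} $w$ if $D_r$ multiplies it by $r^w$.

\subsection{Uniform Coverings and Tilings}

To keep track of the density of a uniform covering, we shrink its sets to tiles of equal volume.

\begin{definition}
A \emph{uniform tiling} $\mathcal T$ of $G$ is a Borel partition $(K_i)_{i\in I}$ into sets of uniformly bounded $d_G$-diameter and of one common volume $\vol(\mathcal T)>0$, together with marked points $p_i\in K_i$. We regard $\mathcal T$ as the metric space $I$ with distance $1+d_G(p_i,p_j)$ for $i\neq j$.
\end{definition}

Large balls of a fixed radius around the marked points form a covering with bounded overlap. The distance above is comparable to the length of the shortest chain of overlapping balls, which is the metric used in \cite{Berge}.

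\begin{example}\label{ex:lattice}
Let $\Gamma$ be a lattice with a bounded Borel fundamental domain $K\ni0$. Then $(\gamma K)_{\gamma\in\Gamma}$ is a uniform tiling of volume $\covol(\Gamma)$. By the \v{S}varc--Milnor lemma, its metric is bi-Lipschitz equivalent to a word metric on $\Gamma$. If $H$ is a finite group, we may cut $K$ into $\#H$ pieces of equal volume. This realizes $\Gamma\times H$ as a uniform tiling of volume $\covol(\Gamma)/\#H$.
\end{example}

The next proposition is known in substance \cite{DKLL,GT}. We include its short proof.

\begin{proposition}\label{prop:positive}
Let $\mathcal T$ and $\mathcal T'$ be uniform tilings of $G$.
\begin{enumerate}[label=(\alph*)]
\item If $\vol(\mathcal T)\geq\vol(\mathcal T')$, there is a Lipschitz injection $\mathcal T\to\mathcal T'$. If equality holds, there is a bi-Lipschitz bijection.
\item If $\g$ has a derivation with non-zero trace, then $\mathcal T$ and $\mathcal T'$ are bi-Lipschitz equivalent. This applies whenever $s\leq2$ or $\dim G\leq6$.
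\end{enumerate}
\end{proposition}

\begin{proof}
Join a tile of $\mathcal T$ to each tile of $\mathcal T'$ that it meets. This bipartite graph is locally finite. Any $m$ tiles of $\mathcal T$ are covered by their neighbours, so in case (a) they have at least $m$ neighbours. Hall's marriage theorem gives an injection along edges. It moves marked points a bounded distance and is therefore Lipschitz. For equal volumes there are such injections in both directions, and the Schr\"oder--Bernstein construction gives a bijection along edges.

In case (b), exponentiating multiples of the derivation gives automorphisms of every positive determinant. Automorphisms are bi-Lipschitz for $d_G$, so we are reduced to equal volumes. A grading of $\g$ by positive integers provides a derivation of positive trace. For $s\leq2$ we use $V_1\oplus V_2$. In dimension at most six, every nilpotent Lie algebra has such a grading by the classification \cite{deGraaf}; see also \cite{Cornulier}.
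\end{proof}

\begin{definition}
We call $G$ \emph{volume rigid} if bi-Lipschitz equivalent uniform tilings of $G$ have the same volume. We call it \emph{strongly volume rigid} if the existence of a Lipschitz injection $\mathcal T\to\mathcal T'$ implies $\vol(\mathcal T)\geq\vol(\mathcal T')$.
\end{definition}

The second property implies the first, as one sees by applying it to a bijection and its inverse.

\section{Blow-Downs and Their Smoothings}
\label{sec:blow}

From now on $\sigma:\mathcal T\to\mathcal T'$ is a Lipschitz injection between uniform tilings of $G$, and
\[\kappa:=\vol(\mathcal T')/\vol(\mathcal T).\]
Define the Borel map $f:G\to G$ by $f(x)=p'_{\sigma(i)}$ for $x\in K_i$. By (F1) there is a constant $L$ with
\begin{equation}\label{eq:coarse}
\|f(x)^{-1}f(y)\|\leq L(1+\|x^{-1}y\|),\qquad x,y\in G.
\end{equation}

\subsection{Definition and Volume Distortion}

\begin{definition}
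For $x\in G$ and $0<\eps\leq1$ let
\[f_{x,\eps}:G_\eps\to G_\eps,\qquad f_{x,\eps}(u)=D_\eps\big(f(x)^{-1}f(x\,D_\eps^{-1}u)\big).\]
A \emph{blow-down} of $f$ is a locally uniform limit of maps $f_{x_k,\eps_k}$, where $\eps_k\to0$ and the points $x_k$ are arbitrary.
\end{definition}

\begin{lemma}\label{lem:blow}
Every sequence $f_{x_k,\eps_k}$ with $\eps_k\to0$ has a locally uniformly convergent subsequence. Every blow-down $h$ is a Lipschitz map of $G_0$ with $h(0)=0$ and
\begin{equation}\label{eq:volume}
\vol h(Z)\geq\kappa\vol Z\qquad\text{for all compact }Z.
\end{equation}
If $\sigma$ is a bi-Lipschitz bijection, then $h$ is a bi-Lipschitz homeomorphism and equality holds in \eqref{eq:volume}.
\end{lemma}

\begin{proof}
We have $f_{x,\eps}(0)=0$, and \eqref{eq:coarse} becomes
\[\|f_{x,\eps}(u)^{-1}*_\eps f_{x,\eps}(u')\|\leq L(\eps+\|u^{-1}*_\eps u'\|).\]
Hence the sequence is locally bounded and asymptotically equicontinuous. The Arzel\`a--Ascoli argument gives a convergent subsequence, and the inequality passes to the limit.

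At least $\eps_k^{-Q}\vol Z/\vol(\mathcal T)$ tiles of $\mathcal T$ meet $x_kD_{\eps_k}^{-1}Z$. Their images under $\sigma$ are distinct tiles of $\mathcal T'$. Apply $y\mapsto D_{\eps_k}(f(x_k)^{-1}y)$ to the union of these images. The resulting set has volume at least $\kappa\vol Z$. Its points have the form $f_{x_k,\eps_k}(u)*_{\eps_k}D_{\eps_k}b$, with $u\in Z$ and $b$ in a fixed bounded set. For large $k$ it therefore lies in any given neighbourhood of the compact set $h(Z)$. This proves \eqref{eq:volume}.

Suppose that $\sigma$ is a bi-Lipschitz bijection, and let $\tilde f$ be the map associated to $\sigma^{-1}$. Moving the $x_k$ a bounded distance does not change the limit, so we may take them to be marked points. Then $\tilde f(f(x_k))=x_k$. Since $\tilde f\circ f$ and $f\circ\tilde f$ move points a bounded distance, any subsequential limit of $\tilde f_{f(x_k),\eps_k}$ is a two-sided inverse of $h$. It is Lipschitz and satisfies \eqref{eq:volume} with $1/\kappa$ in place of $\kappa$.
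\end{proof}

\subsection{Smoothing by a Center of Mass}

We identify $X\in\g$ with the corresponding left-invariant vector field on $G_\eps$. For a smooth map $F:G_\eps\to G_\eps$ define $M_F(x)\in\operatorname{End}(\g)$ by
\[M_F(x)X=\frac{d}{d\tau}\Big|_{\tau=0}F(x)^{-1}*_\eps F(x*_\eps\tau X).\]
Let $M_F'(x)$ be the linear map $X\mapsto(XM_F)(x)$, and put $J_F=(M_F,M_F')$. We call $F$ \emph{regular} if $M_F$ and its left-invariant derivatives of orders one and two are bounded.

The \emph{center of mass} of a compactly supported probability measure $\nu$ on $G_\eps$ is the solution $b$ of
\[\int b^{-1}*_\eps y\,d\nu(y)=0.\]
The $V_i$-component of the integrand is $y_i-b_i$ plus a polynomial in $\eps$ and the lower components of $b$ and $y$. Solving one layer at a time, we see that $b$ exists, is unique, and is a polynomial in $\eps$ and finitely many moments of $\nu$. By uniqueness, the center of mass commutes with left translations and with continuous endomorphisms of $G_\eps$.

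Let $B$ be the open Euclidean unit ball of $\g$. Fix an even function $0\leq\varphi\in C_c^\infty(B)$ of integral one. For a locally bounded Borel map $h:G_\eps\to G_\eps$, let $S_\eps h(x)$ be the center of mass of the image under $h$ of the measure $\varphi(x^{-1}*_\eps y)\,dy$.

\begin{lemma}\label{lem:smooth}
The map $S_\eps h$ is smooth, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item The operation $S_\eps$ commutes with left translations of the source and of the target.
\item The value of $M_{S_\eps h}$ at the origin, and that of each of its left-invariant derivatives, is a polynomial in $\eps$ and finitely many integrals $\int P(h(y))\psi(y)\,dy$. Here the polynomials $P$ and the functions $\psi\in C_c^\infty(B)$ do not depend on $h$ or $\eps$.
\item We have $S_0(\mathrm{id})=\mathrm{id}$, and $S_0(A\circ h)=A\circ S_0h$ for every graded endomorphism $A$.
\end{enumerate}
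\end{lemma}

\begin{proof}
The moments that determine $S_\eps h(x)$ have the form $\int P(h(y))\varphi(x^{-1}*_\eps y)\,dy$. Differentiating under the integral gives smoothness and (b). Parts (a) and (c) follow from the equivariance of the center of mass, the invariance of $\vol$, and $\int y\varphi(y)\,dy=0$.
\end{proof}

Write $\mathcal J(\eps,h):=J_{S_\eps h}(0)$, which depends only on $\eps$ and $h|_B$. By (a) and (b), the map $S_\eps h$ is regular as soon as $h(x)^{-1}*_\eps h(x*_\eps u)$ is bounded for $x\in G_\eps$ and $u\in B$. In particular,
\[F_\eps:=S_\eps(D_\eps\circ f\circ D_\eps^{-1})\]
is regular, and $J_{F_\eps}(D_\eps x)=\mathcal J(\eps,f_{x,\eps})$ is bounded uniformly in $x$ and $\eps$. By (b) and (c), if $\eps_k\to0$ and $A$ is a graded endomorphism, then
\begin{equation}\label{eq:jet}
f_{x_k,\eps_k}\to A\ \text{ locally uniformly}\quad\Longrightarrow\quad J_{F_{\eps_k}}(D_{\eps_k}x_k)\to(A,0).
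\end{equation}

\subsection{Averaging}

A nilpotent group is amenable as a discrete group. Hence there is a right-invariant mean $\E$ on the space of all bounded functions on $G$. We transport it to $G_\eps$ by $D_\eps$ when $\eps>0$.

\begin{lemma}\label{lem:average}
If $\eps>0$ and $F:G_\eps\to G_\eps$ is regular, then $\E[\Lambda M_F]$ commutes with $\partial_\eps$. In particular,
\begin{equation}\label{eq:MC}
\E[M_F]\,[X,Y]_\eps=\E\big[[M_FX,M_FY]_\eps\big],\qquad X,Y\in\g.
\end{equation}
\end{lemma}

\begin{proof}
Evaluate $F^*d\alpha=dF^*\alpha$, for left-invariant forms $\alpha$, on left-invariant vector fields. With $z=X_0\wedge\dots\wedge X_k$, the formula for the exterior derivative gives
\[\partial_\eps(M_Fz)-M_F(\partial_\eps z)=\sum_i(-1)^iX_i\big(M_F(X_0\wedge\cdots\widehat{X_i}\cdots\wedge X_k)\big).\]
If $\xi$, $X\xi$ and $X^2\xi$ are bounded, then $X\xi$ is the uniform limit of the functions $\tau^{-1}(\xi(\,\cdot*_\eps\tau X)-\xi)$, which have mean zero. Thus the right hand side has mean zero.
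\end{proof}

It is essential that this identity has no error term, since we are going to divide it by a power of $\eps$.

\section{Obstructions to Lipschitz Injections}
\label{sec:inj}

\subsection{A Conflict of Exponents}

\begin{proposition}\label{prop:chain}
There are a graded automorphism $A$ of $\g_0$ with $|\det A|\geq\kappa$, positive numbers $\eps_k\to0$, and linear maps $T_k$ of $\Lambda\g$ such that
\[T_k\partial_{\eps_k}=\partial_{\eps_k}T_k,\qquad T_k\to\Lambda A.\]
\end{proposition}

\begin{proof}
Choose $\E$ to be an extreme point of the compact convex set of right-invariant means. It is a probability measure on the Stone--\v{C}ech compactification of the discrete group $G$, and $(g\cdot\xi)(x)=\xi(xg)$ defines a unitary representation on $L^2(\E)$. The only invariant vectors are the constants. Otherwise, conditioning on a superlevel set of a real invariant vector, and on its complement, would decompose $\E$.

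For $g\in G$ let $c_g(x)=\pi f(xg)-\pi f(x)$. Then $c_{gg'}=c_g+g\cdot c_{g'}$ and $\sup|c_g|\leq L(1+\|g\|)$. Fix $X\in V_1$. By the mean ergodic theorem, $c_{mX}/m$ converges in $L^2(\E)$ as the integer $m$ tends to infinity. For $g\in G$ and $g_m=(mX)^{-1}g\,(mX)$, the cocycle identity gives
\[g\cdot c_{mX}-c_{mX}=(mX)\cdot c_{g_m}-c_g.\]
We have $\|g_m\|=o(m)$, because $D_{1/m}g_m=(-X)*_{1/m}D_{1/m}g*_{1/m}X$ tends to zero. The limit of $c_{mX}/m$ is therefore invariant, and so it equals the constant $\overline X:=\E[c_X]\in V_1$. The same limit is obtained along real $m\to\infty$, since $c_{mX}-c_{\lfloor m\rfloor X}$ is uniformly bounded. Consequently, for fixed $u\in\g$ and $\tau>0$, the function
\begin{equation}\label{eq:increment}
x\longmapsto\pi f_{x,\eps}(u*_\eps\tau X)-\pi f_{x,\eps}(u)-\tau\overline X=\eps\,c_{\tau X/\eps}(xD_\eps^{-1}u)-\tau\overline X
\end{equation}
tends to zero in $L^2(\E)$ as $\eps\to0$.

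Enumerate the triples $(u,\tau,X)$ with $u$ in a countable dense set, $\tau>0$ rational, and $X$ in a fixed basis of $V_1$. Choose $\eps_k\to0$ so that the first $k$ functions \eqref{eq:increment} have norm at most $k^{-2}$ for $\eps=\eps_k$. Let $\Omega_k\subset G$ be the set on which all of them have absolute value at most $1/k$. Chebyshev's inequality gives $\E[1_{\Omega_k}]\geq1-1/k$.

Let $h$ be a subsequential limit of maps $f_{x_k,\eps_k}$ with $x_k\in\Omega_k$. By continuity, $\pi h(u*_0\tau X)=\pi h(u)+\tau\overline X$ for all $u$, all real $\tau$, and all basis vectors $X$. Now (F2) shows that
\[h(u*_0\tau X)=h(u)*_0\tau\overline X.\]
The elements $\tau X$ generate $G_0$. Hence $h$ is a graded endomorphism $A$, and it does not depend on the points $x_k$ or on the subsequence. By \eqref{eq:volume} we have $|\det A|\geq\kappa>0$.

Lemma \ref{lem:blow} and \eqref{eq:jet} now imply that $M_{F_{\eps_k}}(D_{\eps_k}x)\to A$ uniformly for $x\in\Omega_k$. These matrices are uniformly bounded on all of $G$, so $T_k:=\E[\Lambda M_{F_{\eps_k}}]$ tends to $\Lambda A$. Lemma \ref{lem:average} gives the commutation relation.
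\end{proof}

To prove that $G$ is strongly volume rigid, it thus suffices to show that any such $A$ has $|\det A|=1$.

\begin{theorem}\label{thm:exponents}
Let $A$ be as in Proposition \ref{prop:chain}. Let $z\in\Lambda\g$, let $\alpha$ be a linear map defined on $\Lambda\g$, and suppose that for some integer $m\geq1$ we have
\[\partial_\eps z=\eps^mz'+O(\eps^{m+1}),\qquad\alpha\circ\partial_\eps=\eps^m\alpha'+O(\eps^{m+1}).\]
Then $\alpha(A^lz')=\alpha'(A^lz)$ for every integer $l\geq0$.
\end{theorem}

\begin{proof}
Divide $\alpha(T_k^l\partial_{\eps_k}z)=\alpha(\partial_{\eps_k}T_k^lz)$ by $\eps_k^m$ and let $k\to\infty$.
\end{proof}

If $z$ has weight $w$, then $z'$ has weight $w+m$. For $A=D_t$ the theorem says that the number $\alpha(z')=\alpha'(z)$ scales both by $t^{w+m}$ and by $t^w$. When this number is non-zero, we must have $t=1$. The same mechanism gives a criterion in terms of standard invariants.

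\begin{corollary}\label{cor:betti}
Suppose that, for each graded automorphism of $\g_0$, all eigenvalues on $V_1$ have the same modulus. If the Betti numbers of $\g$ and $\g_0$ are not all equal, then $G$ is strongly volume rigid.
\end{corollary}

\begin{proof}
In each degree, the rank of $\partial_\eps$ is constant for $\eps>0$ and can only drop at $\eps=0$. By assumption, the total rank $r$ of $\partial_1$ exceeds that of $\partial_0$. On $\Lambda^r(\Lambda\g)$ we therefore have $\Lambda^r\partial_\eps=\eps^m\Delta+O(\eps^{m+1})$ with $m\geq1$ and $\Delta\neq0$. The operator $\Delta$ raises weights by $m$, and by Proposition \ref{prop:chain} it commutes with the map induced by $A$.

Let $t$ be the modulus of the eigenvalues of $A|_{V_1}$. Since $V_i$ is an equivariant quotient of $V_1^{\otimes i}$, the eigenvalues of $A$ on tensors of weight $w$ have modulus $t^w$. As $\Delta\neq0$, we get $t^{w+m}=t^w$ for some $w$. Thus $t=1$ and $|\det A|=1$.
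\end{proof}

\subsection{Concrete Examples}

In the polynomial ring $\R[x_1,x_2,x_3,y_1,y_2,y_3]$, let $W_x$ and $W_y$ be the spans of the $x_i$ and of the $y_i$. Let $\mathcal I$ be the ideal generated by the products $x_iy_j$. We make $\mathfrak m=W_x\oplus W_y\oplus\mathcal I$ into a Lie algebra by declaring the three summands abelian and setting
\[[x_i,y_j]=x_iy_j,\qquad[x_i,P]=x_iP,\qquad[y_j,P]=y_jP,\qquad P\in\mathcal I.\]
The Jacobi identity follows from the commutativity of multiplication. The algebra $\mathfrak m$ is graded by degree and is generated by $\mathfrak m_1=W_x\oplus W_y$.

Fix $s\geq3$ and let $\g_0$ be the quotient of $\mathfrak m$ by all terms of degree greater than $s$. Its layers are $V_i=\mathfrak m_i$. Put $q_x=x_1^2+x_2^2+x_3^2$ and $q_y=y_1^2+y_2^2+y_3^2$. Define an alternating bilinear map $\mu$ with values in $V_s$ by
\[\mu(x_j,x_k)=x_i\,q_y\,y_1^{s-3},\qquad\mu(y_j,y_k)=y_i\,q_x\,x_1^{s-3},\]
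for cyclic permutations $(i,j,k)$ of $(1,2,3)$. We let $\mu$ vanish on $W_x\times W_y$, and whenever one argument has degree at least two.

The values of $\mu$ are central, and $\mu$ vanishes when an argument lies in $[\g_0,\g_0]$. Hence $[\cdot,\cdot]_0+\mu$ is a Lie bracket. It has integer structure constants and the same lower central series as $\g_0$. Let $G(s)$ be the corresponding group, which has step $s$ and admits lattices. Its rescaled brackets are $[\cdot,\cdot]_\eps=[\cdot,\cdot]_0+\eps^{s-2}\mu$.

\begin{theorem}\label{thm:step}
For every $s\geq3$ the group $G(s)$ is strongly volume rigid.
\end{theorem}

\begin{proof}
Let $A$ be as in Proposition \ref{prop:chain}. For $a,a'\in W_x$ and $b,b'\in W_y$ we have $[a+b,a'+b']_0=ab'-a'b$. If $a$ and $b$ are both non-zero, this vanishes only when $a'+b'$ is a multiple of $a+b$. Thus $W_x\cup W_y$ is the set of vectors in $V_1$ whose centralizer in $V_1$ has dimension at least two. It follows that $A^2$ preserves both $W_x$ and $W_y$. It therefore acts on $\g_0$ by a linear substitution $\Phi$ of the variables, which makes sense on all of $\mathfrak m$.

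Write $\partial_\eps=\partial_0+\eps^{s-2}\partial'$. Let $\alpha:\Lambda^2\g\to\mathfrak m_{s+1}$ send $X\wedge Y$ to the part of degree $s+1$ of the bracket in $\mathfrak m$, and extend $\alpha$ by zero to $\Lambda\g$. The Jacobi identity in $\mathfrak m$ gives $\alpha\circ\partial_0=0$. Also, $\alpha\circ\Lambda A^2=\Phi\circ\alpha$. For $z=x_1\wedge x_2\wedge x_3$ we have $\partial_0z=0$ and
\[\partial'z=\sum_{i=1}^3x_i\wedge(x_i\,q_y\,y_1^{s-3}),\qquad\alpha(\partial'z)=q_x\,q_y\,y_1^{s-3}.\]
Apply Theorem \ref{thm:exponents} with $m=s-2$, $z'=\partial'z$, $\alpha'=\alpha\circ\partial'$ and $l=2$. Since $A^2z=\det(\Phi|_{W_x})z$, we obtain
\begin{equation}\label{eq:eigen}
\Phi(q_x\,q_y\,y_1^{s-3})=\det(\Phi|_{W_x})\,q_x\,q_y\,y_1^{s-3}.
\end{equation}
By unique factorization, $\Phi q_x=t^2q_x$ and $\Phi q_y=r^2q_y$ for some $t,r>0$. Hence $\Phi$ is a similarity of ratio $t$ on $W_x$ and of ratio $r$ on $W_y$. If $s>3$, we also get $\Phi y_1=\pm ry_1$. Taking absolute values of the constants in \eqref{eq:eigen} gives $t^2r^{s-1}=t^3$, that is, $t=r^{s-1}$.

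The same argument with $z=y_1\wedge y_2\wedge y_3$ gives $r=t^{s-1}$. As $s\geq3$, this forces $t=r=1$. All eigenvalues of $A$ then have modulus one, so $\kappa\leq|\det A|=1$.
\end{proof}

Together with Example \ref{ex:lattice} and Proposition \ref{prop:positive}(a), this proves the second theorem of the introduction.

\section{Volume Rigidity in Dimension Seven}
\label{sec:seven}

We now read off the term $\mu_1$ in \eqref{eq:bracket} directly from \eqref{eq:MC}. For this we need maps whose derivatives are constant up to an error $o(\sqrt\eps)$. Let $\delta$ be the derivation of $\g_0$ that acts on $V_i$ by $i$. Throughout this section we assume that
\begin{equation}\label{eq:rigid}
\dim V_1\geq2,\quad\text{and every graded derivation of $\g_0$ is a multiple of $\delta$.}
\end{equation}
The graded automorphisms form a real algebraic group, which by \eqref{eq:rigid} has dimension one. It is therefore the direct product of $\{D_r:r>0\}$ and the finite subgroup $\mathcal K$ on which $|\det|=1$. A closely related hypothesis was used for a small scale rigidity problem in \cite{LOW}.

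\subsection{Preliminary Results}

For a smooth map $v:\overline B\to\g$ let $h_v(u)=u*_0v(u)$. Using left-invariant fields on $G_0$, put
\[\nabla_Xv=Xv+[X,v]_0=\Ad(u)^{-1}X\big(\Ad(u)v\big).\]
We view $\nabla v$ as a function with values in $\operatorname{End}(\g)$. Let $\mathcal Lv$ denote its block from $V_1$ to $V_2\oplus\dots\oplus V_s$. For $\|v\|_{C^1}\leq1$, Taylor expansion and Lemma \ref{lem:smooth} give
\begin{equation}\label{eq:taylor}
M_{h_v}=I+\nabla v+O(\|v\|_{C^1}^2),\qquad\mathcal J(0,h_v)=(I,0)+\ell(v)+O(\|v\|_{C^1}^2),
\end{equation}
where each coordinate of $\ell(v)$ has the form $\int\langle v,\psi\rangle$ with $\psi\in C_c^\infty(B;\g)$. The algebraic part of the next proof is Tanaka's prolongation \cite{Tanaka}, compare \cite{LOW}.

\begin{lemma}\label{lem:linear}
There is a constant $C$ such that for every $v$ one can find $c\in\R$ with
\[|c|\leq C\|v\|_{C^1},\qquad|\ell(v)-(c\delta,0)|\leq C\sup_B|\mathcal Lv|.\]
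\end{lemma}

\begin{proof}
All brackets in this proof are those of $\g_0$. We write $\equiv$ for equality up to a left-invariant linear differential operator, independent of $v$, applied to $\mathcal Lv$. Decompose $\nabla v=\sum_ka_k$ with $a_kV_j\subset V_{j+k}$. For $X\in V_1$ and $Y\in V_j$, the identity $\nabla_{[X,Y]}=\nabla_X\nabla_Y-\nabla_Y\nabla_X$ has the components
\begin{equation}\label{eq:flat}
a_k[X,Y]=[a_kX,Y]+[X,a_kY]+X(a_{k+1}Y)-Y(a_{k+j}X).
\end{equation}

For $k\geq1$ we have $a_k|_{V_1}\equiv0$ by definition. Since $[V_1,V_j]=V_{j+1}$, induction on $j$ in \eqref{eq:flat} gives $a_k\equiv0$ for all $k\geq1$.

For $k=0$ we get $a_0[X,Y]\equiv[a_0X,Y]+[X,a_0Y]$. This is a linear system for $a_0$ with constant coefficients. As $V_1$ generates $\g_0$, its exact solutions are the graded derivations. By \eqref{eq:rigid} it follows that $a_0\equiv\lambda\delta$, where $\lambda=\operatorname{tr}(a_0)/Q$.

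For $k=-1$, the pair $b=a_{-1}$ and $\theta(X)=X\lambda$ satisfies, up to $\equiv$, the system
\[b[X,Y]=[X,bY]+j\,\theta(X)Y-1_{\{j=1\}}\theta(Y)X,\qquad X\in V_1,\ Y\in V_j.\]
We claim that this system has no non-zero exact solution with $\theta\in V_1^*$ and $b$ of degree $-1$. If $\theta\neq0$, choose $X,Y_1\in V_1$ with $\theta(X)=1$, $\theta(Y_1)=0$ and $Y_1\neq0$, and let $Y_{j+1}=[X,Y_j]$. Induction gives $bY_{j+1}=(1+\dots+j)Y_j$. Then no $Y_j$ vanishes, contrary to nilpotency. So $\theta=0$, and $b=0$ follows by induction on $j$. By linear algebra we conclude that $a_{-1}\equiv0$ and $X\lambda\equiv0$ for $X\in V_1$. Taking commutators, $X\lambda\equiv0$ for all $X\in\g$.

For $k\leq-2$, descending induction reduces \eqref{eq:flat} to $a_k[X,Y]\equiv[X,a_kY]$, and hence $a_k\equiv0$. In summary,
\begin{equation}\label{eq:prolong}
\nabla v\equiv\lambda\delta,\qquad X\lambda\equiv0\quad\text{for all }X\in\g.
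\end{equation}

A function in $C_c^\infty(B)$ with integral zero is the divergence of a field in $C_c^\infty(B;\g)$. Integrating a function against it is thus the same as integrating the left-invariant first derivatives of that function against other test functions. We use this twice.

First, if $\Ad(u)v(u)$ is constant, then $h_v$ is a left translation, so $\ell(v)=0$. Applying the observation to $\Ad(u)v$, we see that $\ell(v)$ is an integral of $\nabla v$ against test functions. By \eqref{eq:prolong} and integration by parts,
\[\ell(v)=\int\lambda\Psi+O(\sup_B|\mathcal Lv|)\]
for a fixed vector-valued test function $\Psi$. Second, we apply the observation to $\Psi-\varphi\int\Psi$. With $c=\int\lambda\varphi$, the second part of \eqref{eq:prolong} gives $\ell(v)=c\int\Psi+O(\sup_B|\mathcal Lv|)$.

It remains to identify $\int\Psi$. Take $v(u)=\frac{d}{dr}|_{r=1}\,u^{-1}*_0D_ru$. Since $M_{D_r}=D_r$ and $\mathcal J(0,D_r)=(D_r,0)$, the expansions \eqref{eq:taylor} give $\nabla v=\delta$ and $\ell(v)=(\delta,0)$. Here $c=1$ and $\mathcal Lv=0$, so $\int\Psi=(\delta,0)$.
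\end{proof}

Fix a graded automorphism $A_*$ and let $\mathcal R=\{A_*D_r:r>0\}$. Fix $\eta>0$ so small that the points of $\mathcal R$ at distance at most $2\eta$ from $A_*$ form a compact set. The \emph{excess} of a regular map $F:G_\eps\to G_\eps$ is
\[e(F):=\sup_x\dist\big(J_F(x),\mathcal R\times\{0\}\big).\]
The next lemma follows the excess decay scheme of elliptic regularity theory, but it runs from small scales to large ones.

\begin{lemma}\label{lem:decay}
There is a constant $C$, and for every $R\geq2$ a constant $C_R$, with the following property. Let $F:G_\eps\to G_\eps$ be regular, with $\sup|M_F-A_*|\leq\eta$ and $e(F)+\eps\leq1/C_R$. Then $\widetilde F=S_{\eps/R}(D_{1/R}\circ F\circ D_R)$ is regular, and
\begin{align}
e(\widetilde F)&\leq\frac CR\,e(F)+C_R\big(e(F)^2+\eps\big),\label{eq:decay}\\
|M_{\widetilde F}(D_{1/R}x)-M_F(x)|&\leq C_R\big(e(F)+\eps\big),\qquad x\in G_\eps.\label{eq:drift}
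\end{align}
\end{lemma}

\begin{proof}
Put $e=e(F)$ and $h=D_{1/R}\circ F\circ D_R$, which is a map of $G_{\eps/R}$. Since $M_h$ is bounded, $\widetilde F$ is regular. By left translations it suffices to estimate $J_{\widetilde F}(0)$ when $F(0)=0$. Choose $A\in\mathcal R$ with $|M_F(0)-A|\leq e$. We may assume $e\leq\eta$, so $A$ lies in a fixed compact set of automorphisms. Constants in $O_R$ may depend on $R$, while those in $O$ may not.

Since $|M_F'|\leq e$, integration along rays gives $M_F=A+O_R(e)$ on $D_R\overline B$. For $u$ in this set, the curves $\tau\mapsto F(\tau u)$ and $\tau\mapsto\tau Au$ start at the origin. Their left-trivialized velocities in $G_\eps$ are $M_F(\tau u)u$ and $Au$. Integrating one layer at a time gives $F(u)=Au+O_R(e)$. The ordinary derivative of $F$ at $u$ is a polynomial in $(\eps,u,F(u),M_F(u))$, and this polynomial takes the value $A$ at $(0,u,Au,A)$. Hence $h$ is $O_R(e+\eps)$-close to $A$ in $C^1(\overline B)$, and we can write
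\[h=A\circ h_v\ \text{ on }\overline B,\qquad\|v\|_{C^1}=O_R(e+\eps).\]

We have $M_h(u)=D_{1/R}M_F(D_Ru)D_R$. At every point $M_F$ lies within $e$ of a graded map, and this conjugation multiplies its block from $V_1$ to $V_j$ by $R^{1-j}$. The blocks of $M_h$ from $V_1$ to $V_j$ with $j\geq2$ are therefore $O(e/R)$. On the other hand, replacing the product $*_{\eps/R}$ by $*_0$ changes $M_h$ on $B$ by $O_R(\eps)$. Thus \eqref{eq:taylor} gives $M_h=A(I+\nabla v)+O_R(e^2+\eps)$, and so
\[\sup_B|\mathcal Lv|=O(e/R)+O_R(e^2+\eps).\]

By Lemma \ref{lem:smooth} and \eqref{eq:taylor},
\[J_{\widetilde F}(0)=\mathcal J(\eps/R,h)=(A,0)+A\ell(v)+O_R(e^2+\eps).\]
Take $c=O_R(e+\eps)$ from Lemma \ref{lem:linear}. Since $I+c\delta=D_{1+c}+O(c^2)$, we arrive at
\[J_{\widetilde F}(0)=(AD_{1+c},0)+O(e/R)+O_R(e^2+\eps).\]
Both estimates follow.
\end{proof}

\subsection{Main Result}

A bilinear map on $\g$ is a \emph{coboundary} if it has the form
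\[db(X,Y):=[bX,Y]_0+[X,bY]_0-b[X,Y]_0\]
for some $b\in\operatorname{End}(\g)$. The coboundaries form a finite-dimensional vector space. It is preserved by the action $A^*\mu=A^{-1}\mu(A\,\cdot,A\,\cdot)$ of the graded automorphisms.

\begin{theorem}\label{thm:main}
If \eqref{eq:rigid} holds and $\mu_1$ is not a coboundary, then $G$ is volume rigid.
\end{theorem}

\begin{proof}
Suppose that $\sigma$ is a bi-Lipschitz bijection and that $t:=\kappa^{1/Q}\neq1$.

We first identify the blow-downs. Give $V_1$ a $\mathcal K$-invariant inner product. By Lemma \ref{lem:blow} and (F3), the Pansu differential of a blow-down $h$ lies almost everywhere in the finite set $D_t\mathcal K$, and that of $h^{-1}$ lies in $D_{1/t}\mathcal K$. So $D_{1/t}\circ h$ is an isometry, and $h\in D_t\mathcal K$ by (F4). Compactness and \eqref{eq:jet} now give
\[\sup_x\dist\big(J_{F_\eps}(x),D_t\mathcal K\times\{0\}\big)\longrightarrow0\qquad\text{as }\eps\to0.\]
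Since $G_\eps$ is connected and $\mathcal K$ is finite, there is a single $A_*\in D_t\mathcal K$ such that $J_{F_\eps}\to(A_*,0)$ uniformly along some sequence $\eps\to0$.

Next we improve the rate of convergence. In Lemma \ref{lem:decay}, fix $R$ with $C/R\leq\frac12R^{-3/4}$. Take a small $\eps_0$ from the sequence above, put $\eps_k=\eps_0R^{-k}$, and define
\[F^0=F_{\eps_0},\qquad F^{k+1}=S_{\eps_{k+1}}(D_{1/R}\circ F^k\circ D_R).\]
Write $M_k=M_{F^k}$ and $e_k=e(F^k)$. As long as the lemma applies and $C_Re_k\leq\frac12R^{-3/4}$, estimate \eqref{eq:decay} gives $e_{k+1}\leq R^{-3/4}e_k+C_R\eps_k$. Iterating this and summing \eqref{eq:drift}, we find a constant $C'$, independent of $k$ and $\eps_0$, with
\[e_k+\eps_k\leq C'R^{-3k/4}(e_0+\eps_0),\qquad\sup|M_k-A_*|\leq\sup|M_0-A_*|+C'(e_0+\eps_0).\]
For sufficiently small $\eps_0$, these bounds show inductively that the required conditions hold for every $k$.

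By \eqref{eq:drift}, the matrices $M_k(0)$ converge to some $A\in\mathcal R$. We fix $\eps_0$ so small that $A$ is close enough to $A_*$ to have $|\det A|\neq1$. For $x\in G_{\eps_k}$ and $l>k$, summing \eqref{eq:drift} gives
\[|M_k(x)-M_l(D_{R^{k-l}}x)|=O(R^{-3k/4}),\]
uniformly in $x$ and $l$. As $l\to\infty$, the points $D_{R^{k-l}}x$ tend to the origin and $M_l'$ stays bounded, so the second matrix tends to $A$. Thus
\[M_k=A(I+b_k),\qquad\sup|b_k|=O(\eps_k^{3/4}).\]

Finally, insert this in \eqref{eq:MC} and apply $A^{-1}$. Terms quadratic in $b_k$ are $O(\eps_k^{3/2})$. The terms of order $\eps_kb_k$ and $\eps_k^2$ are smaller still. What remains is
\[\eps_k(\mu_1-A^*\mu_1)=d(\E[b_k])+O(\eps_k^{3/2}).\]
Divide by $\eps_k$ and let $k\to\infty$. The space of coboundaries is closed, so it contains $\mu_1-A^*\mu_1$. It then contains $\mu_1-(A^l)^*\mu_1$ for every $l\geq1$. For $l=\#\mathcal K$ we have $A^l=D_r$ with $r\neq1$, and $D_r^*\mu_1=r^{-1}\mu_1$. Hence $(1-r^{-1})\mu_1$ is a coboundary, which is a contradiction.
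\end{proof}

The following Lie algebra is taken from the classification in dimension seven, see \cite{Magnin}. We verify everything that we need about it.

\begin{corollary}\label{cor:seven}
Let $\g$ have the basis $X_1,\dots,X_7$ and the non-zero brackets
\begin{gather*}
[X_1,X_2]=X_3,\quad[X_1,X_3]=X_4,\quad[X_2,X_3]=X_5,\quad[X_1,X_4]=X_6+X_7,\\
[X_2,X_5]=X_6,\quad[X_1,X_6]=X_7,\quad[X_3,X_5]=X_7.
\end{gather*}
Then $G$ admits lattices and is volume rigid.
\end{corollary}

\begin{proof}
Give the basis vectors the degrees $1,1,2,3,3,4,5$. The Jacobi identity needs checking only in total degree at most five. This leaves the triples $(X_1,X_2,X_j)$ with $j=3,4,5$, for which it is immediate. The degrees describe the lower central series, and the structure constants are integers. The algebra $\g_0$ is obtained by deleting $X_7$ from $[X_1,X_4]$. Up to antisymmetry, the only non-zero value of $\mu_1$ on basis vectors is $\mu_1(X_1,X_4)=X_7$.

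For $X,Y\in V_1$ we have $[X,[Y,X_3]_0]_0=\langle X,Y\rangle X_6$, where $X_1,X_2$ are orthonormal. So a graded automorphism is a similarity on $V_1$. It also preserves the line $\R X_2=\{X\in V_1:[X,V_4]_0=0\}$. Its restriction to $V_1$ is therefore $\operatorname{diag}(\pm t,\pm t)$, and \eqref{eq:rigid} follows.

Suppose that $\mu_1=db$. Comparing degrees, we may assume $bV_i\subset V_{i+1}$, say $bX_1=pX_3$ and $bX_2=qX_3$. Since $db$ vanishes on the pairs $(X_1,X_2)$, $(X_1,X_3)$, $(X_2,X_3)$ and $(X_2,X_5)$, we find in turn
\[bX_3=qX_4-pX_5,\qquad bX_4=qX_6,\qquad bX_5=-pX_6,\qquad bX_6=qX_7.\]
But then $db(X_1,X_4)=p[X_3,X_4]_0+q[X_1,X_6]_0-bX_6=0$, whereas $\mu_1(X_1,X_4)=X_7$. So $\mu_1$ is not a coboundary, and Theorem \ref{thm:main} applies.
\end{proof}

The Main Theorem now follows from Theorem \ref{thm:step}, Corollary \ref{cor:seven} and Proposition \ref{prop:positive}, applied to the tilings of Example \ref{ex:lattice}.

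\section{A Look Back and Some Open Problems}
\label{sec:end}

We can now answer the questions from the introduction.

\begin{enumerate}[label=\arabic*)]
\item Lattices in one nilpotent Lie group need not be bi-Lipschitz equivalent. In the groups $G(s)$, and in the group of Corollary \ref{cor:seven}, the covolume is a complete invariant.
\item Let $\Gamma$ be a lattice in one of these groups. Two subgroups of finite index are bi-Lipschitz equivalent exactly when their indices agree. Every index occurs, since $\Gamma$ maps onto $\mathbb Z$. For finite groups $H$ and $H'$, Example \ref{ex:lattice} shows that $\Gamma\times H$ and $\Gamma\times H'$ are bi-Lipschitz equivalent exactly when $\#H=\#H'$. In particular, quasi-isometry and bi-Lipschitz equivalence differ among torsion-free groups of polynomial growth, and among fundamental groups of closed aspherical manifolds.
\item A lattice in $G(s)$ has no injective Lipschitz map into a lattice of larger covolume, and so none into a proper subgroup of finite index.
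\item The smallest step is three, and the smallest dimension is seven. Our examples attain these two values separately.
\end{enumerate}

We have not characterized the volume rigid groups. By Proposition \ref{prop:positive}, it is necessary that every derivation of $\g$ has trace zero. Is this condition sufficient? Corollary \ref{cor:betti} and Theorem \ref{thm:main} both place restrictions on the graded automorphisms of $\g_0$, although the groups $G(s)$ show that these restrictions are not needed in general.

We also do not know whether the group of Corollary \ref{cor:seven} is strongly volume rigid. Bijectivity entered the proof of Theorem \ref{thm:main} only in the identification of the blow-downs, so this is the step that would have to be replaced.

\end{document}
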